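\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\hsum}{\sideset{}{^h}\sum}
\newcommand{\psum}{\sideset{}{^+}\sum}
\newcommand{\ssum}{\sideset{}{^*}\sum}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\dbar}{\partial_{\bar z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Hecke translates of the winding element]{Hecke translates of the winding element beyond the square root of the level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mathbf e$ be the winding element in the rational homology of $X_0(p)$, where $p$ is a large prime. We show that $T_1\mathbf e,\ldots,T_D\mathbf e$ are linearly independent for $D\leq p^{5/7-\eps}$. This extends VanderKam's range $D\leq p^{1/2-\eps}$, past which the Fricke involution makes these vectors almost dependent. The proof combines a weighted $\bar\partial$-estimate on the modular curve with a mollified first moment of central $L$-values. It uses the recently established zero-free half-plane for Dirichlet $L$-functions.
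\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about algebraic points on modular curves rests on the nonvanishing of modular $L$-functions at the central point. For points of large degree it is not enough to count the non-zero central values. One also has to show that the corresponding cusp forms do not all satisfy a linear relation among their first few Fourier coefficients. This requirement comes from Kamienny's extension \cite{K} of Mazur's formal immersion method, and verifying it is a key step in Merel's proof of the uniform boundedness of torsion on elliptic curves \cite{Me}.

Let $p$ be prime and let $S_2^*(p)$ be the set of newforms of weight $2$ for $\Gamma_0(p)$. We write
\[
f(z)=\sum_{n\geq1}\sqrt n\,\lambda_f(n)e(nz),\qquad L(f,s)=\sum_{n\geq1}\frac{\lambda_f(n)}{n^s},
\]
with $\lambda_f(1)=1$. The root number is $\eps_f=\sqrt p\,\lambda_f(p)=\pm1$, and we call $f$ even if $\eps_f=1$. The winding element \cite{Ma} is the class $\mathbf e\in H_1(X_0(p),\mathbb Q)$ whose periods are those of the path from $0$ to $i\infty$. Thus
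\begin{equation}\label{wind}
-2\pi i\int_{T_n\mathbf e}f(z)\,dz=\sqrt n\,\lambda_f(n)L(f,\half).
\end{equation}
The problem is to determine how large $D$ can be with $T_1\mathbf e,\ldots,T_D\mathbf e$ linearly independent.

In \cite{Me}, Merel proved independence when $\max(D^8,400D^4)<p/(\log p)^4$. Parent \cite{P} reached a constant multiple of $p^{1/6}$ by a combinatorial argument that also works in positive characteristic. VanderKam \cite{V} then used averages of central values to obtain the range $D\leq p^{1/2-\eps}$, which to our knowledge is the best in the literature. His theorem has been carried over to higher weights by Banerjee and Majumder \cite{BM}, and the same square-root range appears in Armana's function field analogue \cite{Ar}. On the other hand, the span of all the $T_n\mathbf e$ has dimension equal to the number of $f$ with $L(f,\half)\neq0$. This is at least $(\frac1{48}+o(1))p$ by Iwaniec and Sarnak \cite{IS}, and is conjectured to be asymptotic to $p/24$ \cite{Br}.

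There is a real obstruction at the exponent $1/2$. The natural analytic approach is to show that the form
\begin{equation}\label{form}
\sum_{f\in S_2^*(p)}\frac{L(f,\half)}{(f,f)}\bigg|\sum_{n\leq D}t_n\lambda_f(n)\bigg|^2
\end{equation}
is positive definite by evaluating it asymptotically. But every even form satisfies $f(i/(2\sqrt p))=4f(2i/\sqrt p)$, that is,
\begin{equation}\label{fricke}
\sum_{n\geq1}\sqrt n\,\lambda_f(n)\big(e^{-\pi n/\sqrt p}-4e^{-4\pi n/\sqrt p}\big)=0.
\end{equation}
Truncating this series shows that for $D\geq p^{1/2+\eps}$ the least eigenvalue of \eqref{form} is smaller than every power of $p$. No asymptotic formula with a power saving can tell such an eigenvalue from zero. In this article we get past this obstruction.

\begin{theorem}\label{thm1}
Let $\eps>0$ and let $p$ be a prime that is sufficiently large in terms of $\eps$. If $D\leq p^{5/7-\eps}$ and $t_1,\ldots,t_D\in\mathbb C$ are not all zero, then there is $f\in S_2^*(p)$ such that
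\[
L(f,\half)\sum_{n\leq D}t_n\lambda_f(n)\neq0.
\]
\end{theorem}

\begin{theorem}\label{thm2}
For $p$ and $D$ as in Theorem \ref{thm1}, the classes $T_1\mathbf e,\ldots,T_D\mathbf e$ are linearly independent in $H_1(X_0(p),\mathbb Q)$. Moreover, the first $D$ Fourier coefficients of a linear combination of the newforms with $L(f,\half)\neq0$ can be prescribed arbitrarily.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item One input is very recent. It is OpenAI's theorem \cite{O1,O2} that no Dirichlet $L$-function, including $\zeta(s)$, vanishes in $\Re(s)>11/12$. These papers are preprints. The stronger half-plane $\Re(s)>7/8$ of \cite{O1} comes with a formal verification in Lean. We use the theorem only in Lemma \ref{qrh}, and any fixed half-plane $\Re(s)>\theta$ with $\theta<1$ would give the same exponent $5/7$.
\item It is natural to expect independence for $D\leq p^{1-\eps}$. We do not reach that range, and we prove nothing about independence modulo a given prime.
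\item By Kamienny's criterion, Theorem \ref{thm2} says that the map from the $D$-th symmetric power of $X_0(p)$ to the winding quotient of $J_0(p)$ is a formal immersion at $(\infty,\ldots,\infty)$ in characteristic zero.
\end{enumerate}
\end{remark}

The relations of type \eqref{fricke} are removed by H\"ormander's weighted $L^2$ method \cite{H}, with Selberg's eigenvalue bound \cite{S} in place of positive curvature. Selberg's bound plays a related role in Abramovich's work on gonality \cite{Ab}, and the localisation we obtain is analogous to that of partial Bergman kernels \cite{RS}. The arithmetic part of the proof is a mollified first moment. Mollifiers in this family go back to work such as \cite{KM,IS}.

\subsection{Notation}

We fix $0<\delta<1/100$ and put
\[
M=p^{\delta},\qquad E=p^{5/7},\qquad R=E/M,\qquad X=p^{9/7}.
\]
The letter $\kappa$ denotes a positive constant depending only on $\delta$, and from now on $\eps>0$ is arbitrarily small in terms of $\delta$. Neither need be the same at each occurrence. A quantity is negligible if it is $O(p^{-C})$ for every $C$. We write $n\sim N$ for $N\leq n<2N$, and $c_d(n)$ for the Ramanujan sum. Dirichlet characters are taken to vanish at non-integers.

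Let $\Gamma=\Gamma_0(p)$, $Wz=-1/(pz)$ and $\Gamma^+=\Gamma\cup W\Gamma$. We write $z=x+iy$ and $d\mu=dxdy/y^2$. The Petersson product on $\Gamma\backslash\mathbb H$ is $(f,g)$, with norm $\|f\|$, and we expand cusp forms as $g(z)=\sum_n\sqrt n\,\hat g(n)e(nz)$. Since $f|W=-\eps_ff$, the even newforms span the space $S^+$ of cusp forms with $g|W=-g$. We denote by $\sum^h$ the sum over $f\in S_2^*(p)$ with weights $1/(4\pi(f,f))$, and by $\sum^+$ the same weighted sum restricted to even $f$. For a sequence $a$, $\|a\|$ is its $\ell^2$-norm and
\[
P_a(f)=\sum_n a_n\lambda_f(n).
\]

\section{The mollifier}

Suppose that $p^{9/20}\leq N\leq R$, and put $J=E/N$. We define the minor arcs
\[
\mathfrak m_N=\bigg\{\theta\in[0,1):\ |k\theta-h|\geq\frac1{2\sqrt p}\ \text{ for all integers $h$ and }1\leq k\leq\frac N{\sqrt p\,M^{1/8}}\bigg\}.
\]
Let $\omega$ be a smooth function supported in $[\frac12,2]$ with $\omega^{(j)}\ll_j1$, let $\Upsilon\in L^2(\mathfrak m_N)$ have norm $1$, and set
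\begin{equation}\label{beta}
\beta_m=\omega\Big(\frac mN\Big)\int_{\mathfrak m_N}\Upsilon(\theta)e(m\theta)\,d\theta.
\end{equation}
In particular $\|\beta\|\ll1$. Our mollifier is
\[
\mathscr M(f)=\sum_m\sum_{j\leq J}\frac{\beta_m\mu(j)\lambda_f^*(mj)}{\sqrt j},\qquad\text{where}\quad\lambda_f^*(n)=\sum_{d|n}\frac{\mu(d)\lambda_f(n/d)}{\sqrt d}.
\]

The reason for this choice is that, formally, $L(f,\half)\lambda_f^*(n)=\sum_l\lambda_f(nl)/\sqrt l$. Hence, again formally,
\[
L(f,\half)\mathscr M(f)=\sum_{m,l}\frac{\beta_m\rho(l)\lambda_f(ml)}{\sqrt l},\qquad\text{where}\quad\rho(l)=\sum_{j|l,\ j\leq J}\mu(j).
\]
As $\rho(l)=0$ for $1<l\leq J$, this product should behave like $P_\beta(f)$ when tested on even forms against polynomials of length at most $R$. The restriction to $\mathfrak m_N$ is needed to control the terms with $l>J$. It costs nothing in the end, because the excluded points lie outside a fundamental domain for $\Gamma^+$.

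\subsection{Setting up}

Our first lemma replaces a polynomial $P_t$, which may be extremely small on the even forms, by an equivalent series whose coefficients reflect its true size.

\begin{lemma}\label{norm}
There is an absolute constant $\eta>0$ with the following property. Let $p$ be large, let $D\leq p^{5/7}$ be a positive integer, and let $t\neq0$ be supported on $[1,D]$. Then there are $c>0$ and a sequence $(\alpha_n)_{n\geq1}$ such that $P_\alpha(f)=cP_t(f)$ for every even $f$, and
\[
\psum_f|P_\alpha(f)|^2=1,\qquad\sum_{n\geq1}|\alpha_n|^2e^{2\pi\eta n/D}\ll1.
\]
\end{lemma}

Next let $\alpha$ be any sequence supported on $[1,R]$ with $\|\alpha\|\ll1$. Put
\[
\xi_d=\sum_{\substack{m,\ j\leq J\\ d|mj}}\frac{\beta_m\mu(j)}{j\sqrt m},
\]
which vanishes for $d>2E$. Since $\sum_{d|n}c_d(r)$ is $n$ if $n|r$ and $0$ otherwise,
\begin{equation}\label{xi}
\sum_d\xi_dc_d(r)=\sum_{ml=r}\sqrt m\,\beta_m\rho(l),
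\end{equation}
and this equals $\sqrt r\,\beta_r$ for $r\leq E/2$. Lemma \ref{symbols} below, with $Y=X$, gives the exact formula
\begin{equation}\label{split}
\hsum_fL(f,\half)\mathscr M(f)P_\alpha(f)=I_1+I_2,
\end{equation}
where
\begin{align*}
I_1&=\sum_{d,r}\frac{\xi_dc_d(r)}{\sqrt r}e^{-2\pi rX/(d^2p)}\hsum_fP_\alpha(f)\lambda_f(r),\\
I_2&=\sum_{m,l}\frac{\beta_m\rho(l)}{\sqrt l}e^{-2\pi ml/X}\hsum_f\eps_fP_\alpha(f)\lambda_f(ml).
\end{align*}
Let
\[
\mathscr D=\sum_{d,n}\frac{\xi_d\alpha_nc_d(n)}{\sqrt n}e^{-2\pi nX/(d^2p)}.
\]

\begin{lemma}\label{I1}
We have $I_1=\mathscr D+O(p^{-\kappa})$.
\end{lemma}

\begin{lemma}\label{I2}
We have
\[
I_2=\sum_m\alpha_m\beta_m-\mathscr D+\hsum_f\eps_fP_\alpha(f)P_\beta(f)+O(p^{-\kappa}).
\]
\end{lemma}

These three lemmas are proved in Sections 4--6, and the theorems in Sections 7 and 8.

\section{Auxiliary lemmas}

We shall often use the following consequence of Cauchy's inequality and the divisor bound. If all indices are at most $p^{O(1)}$, then
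\begin{equation}\label{div}
\sum_n\bigg(\sum_j\frac{|a_{nj}|}{\sqrt j}\bigg)^2+\sum_n\bigg(\sum_{j|n}\frac{|a_{n/j}|}{\sqrt j}\bigg)^2\ll p^\eps\|a\|^2.
\end{equation}

\begin{lemma}\label{pet}
For $n,r\geq1$ we have
\[
\hsum_f\lambda_f(n)\lambda_f(r)=\mathbf 1_{n=r}-2\pi\sum_{p|c}\frac{S(n,r;c)}cJ_1\bigg(\frac{4\pi\sqrt{nr}}c\bigg).
\]
If $n<p$ then, with $\Phi(u)=2\pi\sqrt u\,J_1(4\pi\sqrt u)$,
\[
\hsum_f\eps_f\lambda_f(n)\lambda_f(r)=\frac1{\sqrt{nr}}\sum_{p\nmid k}S(n\bar p,r;k)\,\Phi\Big(\frac{nr}{k^2p}\Big).
\]
\end{lemma}
\begin{proof}
The first identity is Petersson's formula \cite[Chapter 14]{IK}. For the second, use $\eps_f\lambda_f(r)=\sqrt p\,\lambda_f(pr)$, and note that $S(n,pr;kp)$ is $-S(n\bar p,r;k)$ if $p\nmid k$ and is $0$ if $p|k$.
\end{proof}

The next lemma is a standard estimate of large sieve type; compare \cite{DFI}.

\begin{lemma}\label{bil}
Let $a$ and $b$ be supported on $[1,N_1]$ and $[1,N_2]$, where $N_1\leq p$ and $N_1N_2\leq p^2$. Then
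\[
\hsum_fP_a(f)P_b(f)=\sum_na_nb_n+O\bigg(p^{\eps}\frac{\sqrt{N_1N_2}}p\Big(1+\frac{N_2}p\Big)^{1/2}\|a\|\|b\|\bigg).
\]
\end{lemma}
\begin{proof}
Opening the Kloosterman sum and applying Cauchy's inequality gives
\[
\Big|\sum_{n,r}a_nb_rS(n,r;c)\Big|\leq(c+N_1)^{1/2}(c+N_2)^{1/2}\|a\|\|b\|.
\]
The argument of $J_1$ in Lemma \ref{pet} is at most $4\pi$, so its power series separates the variables. Thus the modulus $c$ contributes $O(c^{-1}\sqrt{N_1N_2}(1+N_2/p)^{1/2}\|a\|\|b\|)$. We use this for $c\leq p^{10}$, and Weil's bound with $J_1(u)\ll u$ for larger $c$.
\end{proof}

For $(d,ph)=1$ choose $h'$ with $phh'\equiv-1\pmod d$. The coset $W\Gamma$ contains the map
\begin{equation}\label{AL}
\gamma z=\frac{h'}d-\frac1{pd(dz-h)},\qquad\text{for which}\quad\Im(\gamma z)=\frac y{p|dz-h|^2}.
\end{equation}

\begin{lemma}\label{symbols}
Let $\langle r\rangle_f=-2\pi i\int_r^{i\infty}f(z)\,dz$. For $d<p$ and $Y>0$ we have
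\[
\sum_{h\,(\mathrm{mod}\ d)}\langle h/d\rangle_f=\sqrt d\,\lambda_f^*(d)L(f,\half)
\]
and
\[
\ssum_{h\,(\mathrm{mod}\ d)}\langle h/d\rangle_f=\sum_{r\geq1}\frac{\lambda_f(r)c_d(r)}{\sqrt r}\big(e^{-2\pi rY/(d^2p)}+\eps_fe^{-2\pi r/Y}\big).
\]
\end{lemma}
\begin{proof}
For $n<p$, integrating $T_nf$ from $0$ to $i\infty$ gives
\[
\sum_{d|n}\sum_{h\,(\mathrm{mod}\ d)}\langle h/d\rangle_f=\sqrt n\,\lambda_f(n)L(f,\half).
\]
The first formula follows by M\"obius inversion. For the second, cut the path at height $Y/(d^2p)$ and apply \eqref{AL} to the lower part, using $f(\gamma z)\,d(\gamma z)=-\eps_ff(z)\,dz$.
\end{proof}

The following estimate is essentially a case of a result of Bettin \cite{Be}. We include the short proof.

\begin{lemma}\label{first}
For $r<p$ we have
\[
\hsum_fL(f,\half)\lambda_f(r)=r^{-1/2}+O(r^{1/2}p^{-1+\eps}).
\]
\end{lemma}
\begin{proof}
Lemma \ref{symbols} with $d=1$ and $Y=1/p$ shows that $L(f,\half)=\sum_l\lambda_f(l)l^{-1/2}e^{-2\pi l/p^2}$ up to a negligible error. We apply Lemma \ref{pet}. The partial sums of $S(r,l;c)$ over $l$ are $O(c\log c)$. Since $J_1(u)/u$ has bounded variation on $(0,\infty)$, the function $l^{-1/2}J_1(4\pi\sqrt{rl}/c)e^{-2\pi l/p^2}$ has total variation $O(\sqrt r/c)$. So the modulus $c$ contributes $O(\sqrt r\,c^{-1}\log c)$. For $c>p^{10}$ we use Weil's bound instead.
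\end{proof}

In the rest of the paper $\psi$ runs over the primitive characters modulo $q$, including the trivial character when $q=1$.

\begin{lemma}\label{sieve}
Let $1\leq Q,T,Y\leq p^{O(1)}$ and $\mathcal P(\psi,t)=\sum_{n\leq Y}a_n\psi(n)n^{-it}$. Then
\begin{align*}
\sum_{q\leq Q}\sum_\psi\int_{-T}^T|\mathcal P(\psi,t)|^2dt&\ll(Q^2T+Y)\|a\|^2,\\
\sum_{q\leq Q}\sum_\psi\int_{-T}^T|L(\half+it,\psi)\mathcal P(\psi,t)|^2dt&\ll p^\eps\big(Q^2T+Y\sqrt{QT}\big)\|a\|^2.
\end{align*}
\end{lemma}
\begin{proof}
The first bound is Gallagher's hybrid large sieve \cite{G}. The approximate functional equation \cite[Theorem 5.3]{IK}, with its weight written as a Mellin integral, gives
\[
L(\half+it,\psi)\ll1+p^\eps\int_{|u|\leq\log p}\bigg|\sum_{n\leq p^\eps\sqrt{QT}}\frac{\psi(n)}{n^{1/2+\eps+it+iu}}\bigg|du.
\]
Hence the second bound follows from the first and the divisor bound.
\end{proof}

\begin{lemma}\label{qrh}
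Let $q,a,|s|,Y\leq p^{O(1)}$, $Y\geq1$ and $31/32\leq\Re(s)\leq1$. Then $L(s,\psi)\ll p^\eps(1+|s-1|^{-1})$ and
\[
\sum_{\substack{j\leq Y\\(j,a)=1}}\frac{\mu(j)\psi(j)}{j^s}=\frac1{L_a(s,\psi)}+O(p^\eps Y^{-1/32}),
\]
where $L_a(s,\psi)$ is $L(s,\psi)$ without the Euler factors at the primes dividing $a$.
\end{lemma}
\begin{proof}
By \cite{O1,O2}, $L(s,\psi)\neq0$ for $\Re(s)>11/12$. Littlewood's argument with the Borel--Carath\'eodory and three circles theorems \cite[Section 14.2]{T} then gives $L(s,\psi)^{\pm1}\ll(q(2+|s|))^\eps$ for $\Re(s)\geq15/16$, apart from the pole of $\zeta(s)$. The omitted Euler factors and their inverses contribute $O(a^\eps)$. The lemma follows from the truncated Perron formula, on moving the contour until the argument of $L_a$ has real part $15/16$.
\end{proof}

\begin{lemma}\label{kloos}
For $p\nmid k$ we have
\[
S(n\bar p,ml;k)=\sum_{qv=k}\sum_\psi\sum_{d|v}\sum_{g|v}\sum_{\substack{ab=gh\\h|(a,b)}}\vartheta\,\frac{dg}v\,\psi\Big(\frac nd\Big)\psi\Big(\frac mb\Big)\psi\Big(\frac la\Big),
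\]
where the coefficients $\vartheta$ do not depend on $n,m,l$ and satisfy $|\vartheta|\leq k/\varphi(k)$. In the last sum $a$, $b$ and $h$ all divide $g$.
\end{lemma}
\begin{proof}
For $\chi$ modulo $k$ let $\tau(\chi,n)=\sum_{x\,(\mathrm{mod}\ k)}\chi(x)e(nx/k)$. By orthogonality,
\[
S(n\bar p,r;k)=\frac1{\varphi(k)}\sum_\chi\chi(p)\tau(\chi,n)\tau(\chi,r).
\]
Suppose that $\chi$ is induced by $\bar\psi$ modulo $q$, with $k=qv$. Detecting $(x,v)=1$ with the M\"obius function, we find
\[
\tau(\chi,n)=\tau(\bar\psi)\sum_{d|v}d\,\mu(v/d)\bar\psi(v/d)\psi(n/d),
\]
where $|\tau(\bar\psi)|^2=q$. Finally, put $b_0=(g,m)$ and $a=g/b_0$. Then $g|ml$ if and only if $a|l$. Detecting the condition $(a,m/b_0)=1$ by a sum of $\mu(h)$, and writing $b=b_0h$, we get
\[
\psi(ml/g)=\sum_{\substack{ab=gh\\h|(a,b)}}\mu(h)\psi(h)\psi(m/b)\psi(l/a).\qedhere
\]
\end{proof}

\subsection{Transforms of the Bessel function}

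The classical formula $\int_0^\infty J_1(x)e^{-ax^2}dx=1-e^{-1/(4a)}$ gives
\begin{equation}\label{weber}
\int_0^\infty\Phi(u)e^{-2\pi u/Y}\frac{du}u=1-e^{-2\pi Y}.
\end{equation}
We use a smooth dyadic partition of unity to write $\Phi=\sum_U\Phi_U$, where $U\in2^{\mathbb Z}$ and $\Phi_U$ is supported in $[U/2,2U]$. Put
\[
\nu=\min(1,U),\qquad T=1+\sqrt U,\qquad\text{so that}\quad\nu T^2\ll U.
\]
For $|\sigma|\leq2$ the Mellin transform of $\Phi_U$ satisfies
\begin{equation}\label{mellin}
\widetilde\Phi_U(\sigma+it)\ll\nu U^\sigma,\qquad\text{and}\qquad\widetilde\Phi_U(\sigma+it)\ll_CU^\sigma|t|^{-C}\quad\text{if }|t|\geq p^\eps T.
\end{equation}
For $U\leq1$ this follows from the power series of $J_1$. For $U>1$, $\Phi(u)$ is a sum of two terms with amplitudes of size $u^{1/4}$ and phases $\pm4\pi\sqrt u$. In the variable $\log u$, the phase $t\log u\pm4\pi\sqrt u$ has second derivative of size $\sqrt U$. The two bounds then follow from the second derivative test and from integration by parts.

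\section{Proof of Lemma \ref{norm}}

In this section integrals are over $\Gamma\backslash\mathbb H$ unless indicated otherwise, and implied constants are absolute. Let $0<\eta<1/(4\pi)$ be a small constant and put $y_0=\eta/D$. Each of $\Gamma$ and $W\Gamma$ contains at most one coset $\Gamma_\infty\gamma$ with $\Im(\gamma z)>1/p$. So for large $p$ there are at most two $\gamma\in\Gamma_\infty\backslash\Gamma^+$ with $\Im(\gamma z)\geq y_0/2$.

Let $h_0(y)=4\pi D(y-y_0-y_0\log(y/y_0))$ for $y\geq y_0$, and $h_0(y)=0$ otherwise. Fix a smooth function $\chi_0$ with values in $[0,1]$ that equals $1$ on $(0,\half]$ and $0$ on $[1,\infty)$. Define the $\Gamma^+$-invariant functions
\[
h(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma^+}h_0(\Im(\gamma z)),\qquad\chi(z)=\prod_{\gamma\in\Gamma_\infty\backslash\Gamma^+}\chi_0\Big(\frac{\Im(\gamma z)}{y_0}\Big).
\]
The function $h$ is non-negative, $C^1$ and piecewise smooth, and
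\begin{equation}\label{lap}
0\leq y^2(h_{xx}+h_{yy})\leq8\pi\eta.
\end{equation}
Both $h$ and $\nabla h$ vanish on the support of $\chi$, and $y|\nabla\chi|\ll1$. Also $\chi=1$ outside the set $\mathcal N\subset\Gamma\backslash\mathbb H$ on which $\Im(\gamma z)\geq y_0/2$ for some $\gamma\in\Gamma^+$. We have $\mu(\mathcal N)\leq4/y_0=o(p)$, whereas $\mu(\Gamma\backslash\mathbb H)=\pi(p+1)/3$.

\subsection{A weighted $\bar\partial$-estimate}

\begin{lemma}\label{dbar}
Suppose that $\eta$ is small enough and $p$ is large. Let $G$ be a smooth square-integrable function of weight $2$ for $\Gamma$ such that $G|W=-G$ and $\dbar G$ has compact support modulo $\Gamma$. Then there is $g'\in S^+$ with the same first $D$ Fourier coefficients at $\infty$ as $G$, and with
\[
\|G-g'\|^2\ll\int|\dbar G|^2y^2e^h\,dxdy.
\]
\end{lemma}
\begin{proof}
Let $v$ be a smooth $\Gamma$-invariant function, compactly supported modulo $\Gamma$, with $v\circ W=-v$. We claim that
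\begin{equation}\label{poinc}
\int|v|^2e^{-h}\,d\mu\ll\int|\dbar v|^2e^{-h}\,dxdy.
\end{equation}
Put $w=ve^{-h/2}$, $\nabla_1=\partial_x+ih_y/2$ and $\nabla_2=\partial_y-ih_x/2$, and let
\[
\mathcal E=\int\big(|\nabla_1w|^2+|\nabla_2w|^2\big)\,dxdy.
\]
We have $2e^{-h/2}\dbar v=(\nabla_1+i\nabla_2)w$ and $[\nabla_1,\nabla_2]=-\frac i2(h_{xx}+h_{yy})$. Integration by parts and \eqref{lap} give
\begin{equation}\label{boch}
4\int|\dbar v|^2e^{-h}\,dxdy=\mathcal E-\frac12\int(h_{xx}+h_{yy})|w|^2\,dxdy\geq\mathcal E-4\pi\eta\int|w|^2\,d\mu.
\end{equation}

Selberg's theorem \cite{S} states that $\int|\nabla u|^2dxdy\geq\frac3{16}\int|u|^2d\mu$ for every $u$ of mean zero on $\Gamma\backslash\mathbb H$. We apply it twice. First take $u$ to be $|w|$ minus its mean. Since $|\nabla|w||^2\leq|\nabla_1w|^2+|\nabla_2w|^2$ almost everywhere, we get
\[
\int_{\mathcal N}|w|^2\,d\mu\ll\mathcal E+\frac{\mu(\mathcal N)}p\int|w|^2\,d\mu.
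\]
Next take $u=\chi w$, which has mean zero because it changes sign under $W$. On its support $\nabla_1=\partial_x$ and $\nabla_2=\partial_y$, so
\[
\int|\chi w|^2\,d\mu\ll\mathcal E+\int_{\mathcal N}|w|^2\,d\mu.
\]
As $\mu(\mathcal N)=o(p)$, these two bounds show that $\int|w|^2d\mu\ll\mathcal E$ for large $p$. The implied constant does not depend on $\eta$. So \eqref{poinc} follows from \eqref{boch} when $\eta$ is small enough.

By \eqref{poinc}, the functional
\[
\dbar v\longmapsto\int G\,\dbar v\,dxdy=-\int v\,\dbar G\,dxdy
\]
is bounded for the norm of $L^2(e^{-h}dxdy)$. The Hahn--Banach and Riesz theorems provide a function $G_1$, with the same transformation laws as $G$, such that
\[
\int|G_1|^2e^h\,dxdy\ll\int|\dbar G|^2y^2e^h\,dxdy\qquad\text{and}\qquad\int(G-G_1)\dbar v\,dxdy=0.
\]
The last identity also holds when $v\circ W=v$, by symmetry. Hence $g'=G-G_1$ is holomorphic by Weyl's lemma. It is square-integrable, so $g'\in S^+$.

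For large $y$, the function $G_1$ is holomorphic and $e^h$ is a constant multiple of $e^{4\pi Dy}y^{-4\pi\eta}$. The integral $\int^\infty e^{4\pi(D-n)y}y^{-4\pi\eta}dy$ diverges for $n\leq D$. Therefore the Fourier coefficients of $G_1$ of index $n\leq D$ vanish.
\end{proof}

\subsection{Deduction of Lemma \ref{norm}}

Consider the functional $\ell(g)=\sum_{n\leq D}t_n\hat g(n)$ on $S^+$. Choose $n$ with $t_n\neq0$. Extend $(1-\chi_0(y/2))e(nz)$ from the region $y\geq1$ to its $\Gamma^+$-translates by the transformation laws, and by zero elsewhere. Applying Lemma \ref{dbar} to this function shows that $\ell\neq0$. Since $\|\ell\|^2=4\pi\sum^+|P_t(f)|^2$, we may rescale $t$ so that $\sum^+|P_t(f)|^2=1$.

Now let $g\in S^+$ and apply Lemma \ref{dbar} to $G=(1-\chi)g$. Here $\dbar G=-g\,\dbar\chi$ is supported in $\mathcal N$, and $h=0$ on its support. Also $G=g$ near the cusps, so $\ell(g)=\ell(g')$. Thus
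\[
|\ell(g)|^2\ll\|g'\|^2\ll\int_{\mathcal N}|g|^2\,dxdy\leq2\int_{y_0/2}^\infty\int_0^1|g|^2\,dxdy\ll\sum_{n\geq1}|\hat g(n)|^2e^{-2\pi\eta n/D}.
\]
By duality, $\ell(g)=\sum_n\alpha_n\hat g(n)$ on $S^+$ for some sequence with $\sum_n|\alpha_n|^2e^{2\pi\eta n/D}\ll1$. This proves Lemma \ref{norm}.

\section{Evaluating $I_1$}

Since $d\leq2E$, the terms of $I_1$ with $r>p^{\eps}E^2p/X=p^{8/7+\eps}$ are negligible. For the remaining $r$ put
\[
b_r=\sum_d\frac{\xi_dc_d(r)}{\sqrt r}e^{-2\pi rX/(d^2p)}.
\]
From the definition of $\xi_d$ and the bound $|c_d(r)|\leq\sum_{n|(d,r)}n$ we have
\[
\sqrt d\,|\xi_d|\leq\sum_k\frac1{\sqrt k}\sum_{mj=dk}\frac{|\beta_m|}{\sqrt j},\qquad|b_r|\leq\sum_{nj=r}\frac1{\sqrt j}\sum_k\frac{\sqrt{nk}\,|\xi_{nk}|}{\sqrt k}.
\]
So $\|b\|\ll p^\eps$ by \eqref{div}. We apply Lemma \ref{bil} with $N_1=R$ and $N_2=p^{8/7+\eps}$. The diagonal term is $\mathscr D$, and the error is
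\[
\ll R^{1/2}p^{8/7-3/2+\eps}=p^\eps M^{-1/2}.
\]
This proves Lemma \ref{I1}.

\section{Evaluating $I_2$}

\subsection{Reduction to a contour integral}

By Lemma \ref{bil} and Cauchy's inequality, the terms of $I_2$ with $l=1$ give
\[
\hsum_f\eps_fP_\alpha(f)P_\beta(f)+O(R/X).
\]
By Lemma \ref{pet}, the other terms give
\begin{equation}\label{rest}
\sum_{n,m}\frac{\alpha_n\beta_m}{\sqrt{nm}}\sum_{p\nmid k}\sum_{l\geq2}\frac{\rho(l)S(n\bar p,ml;k)}l\,\Psi\Big(\frac{nml}{k^2p}\Big),
\end{equation}
where $\Psi(u)=\Phi(u)e^{-2\pi uk^2p/(nX)}$.

The periodic function $l\mapsto\rho(l)S(n\bar p,ml;k)$ has mean value
\[
c_k(n)\sum_{j\leq J,\ k|mj}\frac{\mu(j)}j.
\]
Replace the sum over $l$ in \eqref{rest} by this mean value times $\int_0^\infty\Psi(u)\,du/u$. By \eqref{weber} and \eqref{xi}, the result is
\[
\sum_{k,n}\frac{\xi_k\alpha_nc_k(n)}{\sqrt n}\big(1-e^{-2\pi nX/(k^2p)}\big)=\sum_m\alpha_m\beta_m-\mathscr D.
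\]
It remains to show that the error in this replacement is $O(p^{-\kappa})$.

For $k>p^{20}$ the mean value is zero, and these $k$ contribute $O(p^{-1})$ by Weil's bound and $\Phi(u)\ll u$. For $k\leq p^{20}$ we split $n$ into dyadic ranges $n\sim R_1$. We also write $\Psi=\sum_U\Psi_U$, where $\Psi_U$ is defined with $\Phi_U$ in place of $\Phi$. If $U<p^{-50}$ the sum over $l$ is empty and the integral is $O(U)$, so these $U$ contribute $O(p^{-1})$. The exponential factor lets us assume further that
\begin{equation}\label{cut}
Uk^2p\leq p^\eps R_1X.
\end{equation}

The series $Z(s)=\sum_{l\geq2}\rho(l)S(n\bar p,ml;k)l^{-s}$ is holomorphic except for a possible simple pole at $s=1$, whose residue is the above mean value. So for given $n,m,k,U$ the error in the replacement is
\begin{equation}\label{contour}
\frac1{2\pi i}\int_{(-\sigma)}\widetilde\Psi_U(w)\Big(\frac{k^2p}{nm}\Big)^wZ(1+w)\,dw\qquad(0<\sigma\leq\half).
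\end{equation}

We insert Lemma \ref{kloos} into $Z(s)$. The sum over $l$ becomes $a^{-s}\mathcal C_a(s,\psi)$, where
\begin{equation}\label{C}
\mathcal C_a(s,\psi)=L(s,\psi)\sum_{j_0|a}\mu(j_0)\sum_{\substack{j\leq J/j_0\\(j,a)=1}}\frac{\mu(j)\psi(j)}{j^s}-\mathbf 1_{a=1}.
\end{equation}
Since $\sum_{j_0|a}\mu(j_0)=\mathbf 1_{a=1}$, Lemma \ref{qrh} gives
\begin{equation}\label{Cbound}
\mathcal C_a(s,\psi)\ll p^\eps\min(1,a/J)^{1/32}
\end{equation}
for $31/32\leq\Re(s)\leq1-\eps$ and $|s|\leq p^{O(1)}$.

Finally we localise the variables of Lemma \ref{kloos} to dyadic ranges
\[
q\sim Q,\qquad v\sim V,\qquad a\sim A,\qquad b\sim B,\qquad h\sim H.
\]
There are $O((\log p)^7)$ choices of $(R_1,U,Q,V,A,B,H)$. We fix one and call its contribution $\mathcal T$. It suffices to prove that $\mathcal T\ll p^{-\kappa}$. Each $\mathcal C_a(1+w,\psi)$ is holomorphic in $\Re(w)<0$, so $\sigma$ may depend on this choice. Put
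\[
K=QV,\qquad\Theta=\frac{KT}A,\qquad\Lambda=\frac{UK^2p}{R_1NA}.
\]
Informally, $\Lambda$ is the size of $l/a$. We have $AB\ll HV$ and $H\ll B$. Together with $\nu T^2\ll U$ and \eqref{cut}, these give
\begin{equation}\label{sizes}
BQT\ll H\Theta,\qquad QT\ll\Theta,\qquad\nu\Theta^2\ll\frac{\Lambda NR_1}{pA},\qquad\Lambda N\ll p^\eps X.
\end{equation}

\subsection{The minor arc condition}

We claim that $\mathcal T$ is negligible if $BQT\leq Np^{-1/2}M^{-1/4}$. Indeed, in this case $bq\leq Np^{-1/2}M^{-1/8}$. So every $\theta\in\mathfrak m_N$ is at distance at least
\[
\frac1{2bq\sqrt p}\geq\frac{TM^{1/4}}{8N}
\]
from every fraction with denominator $bq$. By \eqref{mellin} (see also the next paragraph) we may restrict \eqref{contour} to $|\Im(w)|\leq p^\eps T$. The function $m\mapsto\psi(m/b)$ has period $bq$. Hence Poisson summation and integration by parts show that
\[
\sum_m\omega\Big(\frac mN\Big)\psi\Big(\frac mb\Big)\frac{e(m\theta)}{m^{1/2+w}}
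\]
is negligible for $\theta\in\mathfrak m_N$, and the claim follows from \eqref{beta}. By \eqref{sizes} we may therefore assume that
\begin{equation}\label{gap}
H\Theta\gg Np^{-1/2}M^{-1/4}.
\end{equation}

\subsection{Applying the large sieve}

To separate $n$ from $k$ we use
\[
\widetilde\Psi_U(w)=\frac1{2\pi i}\int_{(\eps)}\Gamma(s)\Big(\frac{nX}{2\pi k^2p}\Big)^s\widetilde\Phi_U(w-s)\,ds.
\]
As $\Gamma(s)$ decays exponentially, this costs only a factor $p^\eps$, and $\widetilde\Psi_U$ inherits the decay in \eqref{mellin}. Thus
\[
\mathcal T\ll p^\eps\nu\Lambda^{-\sigma}\int_{|t|\leq p^\eps T}\sum_{q,\psi,v}\ \sum_{d,a,b,h}\frac{dg}{Va}\big|\mathcal A_d\,\mathcal B_b\,\mathcal C_a(1-\sigma+it,\psi)\big|\,dt
\]
up to a negligible error. Here $g=ab/h$, both $d$ and $g$ divide $v$, and
\[
\mathcal A_d=\frac1{\sqrt{R_1}}\sum_{n\sim R_1}\alpha_n'\psi\Big(\frac nd\Big)n^{-it},\qquad\mathcal B_b=\frac1{\sqrt N}\sum_m\beta_m'\psi\Big(\frac mb\Big)m^{-it},
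\]
for some fixed sequences with $\alpha_n'\ll|\alpha_n|$ and $\beta_m'\ll|\beta_m|$.

For each $v$ there are $O(p^\eps)$ choices of $d,a,b,h$. The numbers of $v\sim V$ divisible by $d$ and by $g$ are $O(V/d)$ and $O(V/g)$. So Cauchy's inequality gives
\begin{equation}\label{CS}
|\mathcal T|^2\ll p^\eps\Lambda^{-2\sigma}\mathcal S_1\mathcal S_2,
\end{equation}
where
\[
\mathcal S_1=\nu\sum_{d<2V}d\sum_{q,\psi}\int|\mathcal A_d|^2dt,\qquad\mathcal S_2=\nu\sum_{b\sim B}\sum_{\substack{h\sim H\\h|b}}\sum_{\substack{a\sim A\\h|a}}\frac b{ah}\sum_{q,\psi}\int|\mathcal B_b\mathcal C_a|^2dt.
\]
By \eqref{sizes} we have $VQ^2T\ll A\Theta^2$. Lemma \ref{sieve} therefore gives
\begin{equation}\label{S1}
\mathcal S_1\ll p^\eps\nu\sum_{d<2V}\Big(1+\frac{dQ^2T}{R_1}\Big)\sum_{d|n}|\alpha_n|^2\ll p^\eps\Big(1+\frac{\Lambda N}p\Big).
\end{equation}
In $\mathcal S_2$ the sum of $1/(ah)$ over $a$ is $O(H^{-2})$. Also, by \eqref{sizes},
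\begin{equation}\label{BQ}
\frac{\nu BQ^2T}{H^2N}\ll\frac{\nu\Theta^2}N\ll\frac{\Lambda R}p.
\end{equation}

\subsection{Deduction of Lemma \ref{I2}}

Suppose first that $\Lambda\leq p/R$, so that $\mathcal S_1\ll p^\eps$. Let $\eps\leq\sigma\leq1/32$. We bound $\mathcal C_a$ by \eqref{Cbound} and apply Lemma \ref{sieve} to $\mathcal B_b$. With \eqref{CS} and \eqref{BQ} this gives
\begin{equation}\label{short}
|\mathcal T|^2\ll p^\eps\Lambda^{-2\sigma}\min\Big(1,\frac AJ\Big)^{1/16}\Big(\frac\nu{H^2}+\frac{\Lambda R}p\Big).
\end{equation}
The last factor is $O(1)$. If $\Lambda\geq M^{1/8}$ we take $\sigma=1/32$ and obtain $|\mathcal T|^2\ll p^\eps M^{-1/128}$. Otherwise we take $\sigma=\eps$, so that $\Lambda^{-2\sigma}\ll p^{O(\eps)}$. The same bound then follows if $A\leq JM^{-1/8}$.

This leaves $\Lambda<M^{1/8}$ and $A>JM^{-1/8}$. Since $J=RM/N$, \eqref{sizes} gives $\nu\Theta^2\ll N^2p^{-1}M^{-3/4}$. Hence $\nu/H^2\ll M^{-1/4}$ by \eqref{gap}. Also $\Lambda R/p\leq p^{-2/7}$. So \eqref{short} gives $|\mathcal T|^2\ll p^\eps M^{-1/4}$.

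Now suppose that $\Lambda>p/R$. By Mellin inversion, the term $-\mathbf 1_{a=1}$ in \eqref{C} contributes multiples of $\Psi_U(nm/(k^2p))$. These vanish unless $\Lambda\ll1$, so that term may be omitted. We split the sum over $j$ in \eqref{C} into ranges $j\sim J'$ with $1\leq J'\leq J$, and keep the notation $\mathcal T$ and $\mathcal S_2$ for one such range. Put $\Lambda'=\Lambda/J'$. Then
\begin{equation}\label{Lprime}
\Lambda'>\frac{pN}{RE}\geq p^{3/140},\qquad\Lambda N\leq\Lambda'E.
\end{equation}
The product of $\mathcal B_b$ with the sums over $j_0$ and $j$ is, up to a factor of modulus $1$, a Dirichlet polynomial of length $O(NJ'/b)$. The sum of the squared moduli of its coefficients is
\[
\ll p^\eps J'^{\,2\sigma-1}N^{-1}\sum_{b|m}|\beta_m|^2.
\]

If $\Lambda'\leq p^{2/7}$ we take $\sigma=1/32$ and bound $L(s,\psi)$ by Lemma \ref{qrh}. The first part of Lemma \ref{sieve} and \eqref{BQ} give
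\[
\mathcal S_2\ll p^\eps J'^{\,1/16}\Big(1+\frac{\Lambda'R}p\Big)\ll p^\eps J'^{\,1/16}.
\]
Here $\Lambda N\leq p$ by \eqref{Lprime}, so $\mathcal S_1\ll p^\eps$. Thus $|\mathcal T|^2\ll p^\eps\Lambda'^{\,-1/16}\ll p^{-3/2240+\eps}$.

If $\Lambda'>p^{2/7}$ we take $\sigma=1/2$. The second part of Lemma \ref{sieve} and \eqref{BQ} give
\[
\mathcal S_2\ll p^\eps J'\Big(\nu\sqrt{QT}+\frac{\Lambda'R}p\Big).
\]
By \eqref{sizes}, $\nu\sqrt{QT}\ll(\nu\Theta^2)^{1/4}\ll p^\eps(XR/p)^{1/4}\leq p^{1/4+\eps}$. Hence
\[
|\mathcal T|^2\ll p^\eps\Big(1+\frac{\Lambda N}p\Big)\Big(\frac{p^{1/4}}{\Lambda'}+\frac Rp\Big)\ll p^\eps\bigg(p^{1/4}\Big(\frac1{\Lambda'}+\frac Ep\Big)+\frac{XR}{p^2}\bigg),
\]
where we used \eqref{Lprime} and $\Lambda N\ll p^\eps X$. This is $O(p^\eps(p^{-1/28}+M^{-1}))$. So $\mathcal T\ll p^{-\kappa}$ in every case, and Lemma \ref{I2} follows.

\section{Proof of Theorem \ref{thm1}}

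As $\delta$ is arbitrarily small, it is enough to treat $D\leq E/M^4$. Suppose that $t\neq0$ is supported on $[1,D]$ and that $L(f,\half)P_t(f)=0$ for all $f$. Take $\alpha$ from Lemma \ref{norm} and truncate it at $D_1=E/M^3$. This changes each $P_\alpha(f)$ by a negligible amount. Since $L(f,\half)=0$ for odd $f$, we now have
\begin{equation}\label{null}
\|\alpha\|\ll1,\qquad\psum_f|P_\alpha(f)|^2=1+o(1),\qquad L(f,\half)P_\alpha(f)\text{ is negligible for all }f.
\end{equation}

Define the cusp form $F=\sum^+P_\alpha(f)f\in S^+$. Its coefficients satisfy $\hat F(m)\ll m^\eps$ by Deligne's bound, and $\sum_{m\leq R}|\hat F(m)|^2\ll1$ by Lemma \ref{bil} and duality. Let
\[
\mathcal F=\{z:\ 0\leq x<1,\ \Im(\gamma z)\leq y\text{ for all }\gamma\in\Gamma^+\},
\]
which is a fundamental domain for $\Gamma^+$. Put $y_1=M^2/E$ and $y_2=p^{-23/50}$.

\subsection{Localising near the cusps}

We shall prove that
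\begin{equation}\label{local}
\int_{\mathcal F\cap\{y<y_2\}}|F|^2\,dxdy\ll p^{-\kappa}.
\end{equation}

We begin with the part $y<y_1$. Let $F_0=\sum^hP_\alpha(f)f$, so that $F=\half(F_0-F_0|W)$. Lemma \ref{bil} gives
\[
4\pi\|F_0\|^2=\|\alpha\|^2+O(p^{-1/4}),\qquad\sum_{n\leq D_1}|\hat F_0(n)-\alpha_n|^2\ll p^{-1/2}.
\]
The strip $\{0\leq x<1,\ y\geq y_1\}$ embeds in $\Gamma\backslash\mathbb H$, because $y_1>1/p$. Since $D_1y_1=1/M$, the integral of $|F_0|^2$ over this strip is
\[
\frac1{4\pi}\sum_n|\hat F_0(n)|^2e^{-4\pi ny_1}\geq\|F_0\|^2-O(M^{-1}).
\]
The set $\mathcal F\cap\{y<y_1\}$ and its image under $W$ both project into the complement of the strip. So the part of \eqref{local} with $y<y_1$ is $O(M^{-1})$.

For the remaining part we use the mollifier. By \eqref{null}, the left side of \eqref{split} is negligible. By Lemmas \ref{I1}, \ref{I2} and \ref{bil}, its right side is
\[
\hsum_f(1+\eps_f)P_\alpha(f)P_\beta(f)+O(p^{-\kappa})=2\sum_m\beta_m\hat F(m)+O(p^{-\kappa}).
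\]
Taking the supremum over $\Upsilon$ in \eqref{beta}, we obtain
\begin{equation}\label{minor}
\int_{\mathfrak m_N}\bigg|\sum_m\hat F(m)\omega\Big(\frac mN\Big)e(m\theta)\bigg|^2d\theta\ll p^{-\kappa}\qquad(p^{9/20}\leq N\leq R).
\end{equation}

Fix $y\in[y_1,y_2]$ and apply a smooth dyadic partition of unity to
\[
\sqrt y\,F(\theta+iy)=\sum_m\hat F(m)\sqrt{my}\,e^{-2\pi my}e(m\theta).
\]
The pieces with $N>p^\eps/y$ are negligible. Those with $N<p^{9/20}$ have total mean square $O(p^{9/20}y_2)=O(p^{-1/100})$. Every other piece has $N\leq R$ and has the shape in \eqref{minor}, with the derivatives of $\omega$ bounded uniformly in $y$ and $N$.

For such $N$, we claim that $\theta+iy\in\mathcal F$ implies $\theta\in\mathfrak m_N$. Let $1\leq k\leq Np^{-1/2}M^{-1/8}$, so that $ky\leq1/(2\sqrt p)$. Applying \eqref{AL} to $h/k$ in lowest terms gives $(k\theta-h)^2+k^2y^2\geq1/p$. Hence $|k\theta-h|\geq1/(2\sqrt p)$, as claimed. So \eqref{minor} yields
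\[
\int_{\{\theta:\ \theta+iy\in\mathcal F\}}|F(\theta+iy)|^2\,d\theta\ll p^{-\kappa}y^{-1}.
\]
Integrating over $y_1\leq y\leq y_2$ completes the proof of \eqref{local}.

\subsection{Deduction of Theorem \ref{thm1}}

For even $f$ we have
\[
P_\alpha(f)=4\pi(F,f)=8\pi\int_{\mathcal F}F\bar f\,dxdy.
\]
Since $y_2>p^{-1/2}$, the whole strip $\{0\leq x<1,\ y\geq y_2\}$ lies in $\mathcal F$. Up to a negligible error, its contribution to this integral is $P_a(f)$, where
\[
a_n=2\hat F(n)e^{-4\pi ny_2}\quad\text{for }n\leq D_2=p^{47/100},
\]
and $a_n=0$ otherwise. By \eqref{local} and Bessel's inequality,
\begin{equation}\label{approx}
\psum_f|P_\alpha(f)-P_a(f)|^2\ll p^{-\kappa}.
\end{equation}
We have $\|a\|\ll1$, and \eqref{null}, \eqref{approx} and Lemma \ref{bil} show that $\|a\|\gg1$. We have thus replaced $P_\alpha$ by a polynomial shorter than $\sqrt p$, which is the range treated in \cite{V}. We estimate
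\[
\mathcal Q=\hsum_fL(f,\half)|P_a(f)|^2
\]
in two ways.

By Lemma \ref{symbols} with $d=1$ and $Y=\sqrt p$, and the Hecke relations,
\[
L(f,\half)P_a(f)=(1+\eps_f)\sum_{d,m,l}\frac{a_{dm}\lambda_f(ml)}{\sqrt{dl}}e^{-2\pi dl/\sqrt p}.
\]
Up to a negligible error, the sum on the right is a polynomial of length $D_2p^{1/2+\eps}<p$. Its coefficients have norm $O(p^\eps)$ by \eqref{div}. So $\sum^h|L(f,\half)P_a(f)|^2\ll p^\eps$ by Lemma \ref{bil}. From \eqref{null}, \eqref{approx} and Cauchy's inequality we get
\begin{equation}\label{upper}
\mathcal Q=\psum_f\big(P_a(f)-P_\alpha(f)\big)L(f,\half)\overline{P_a(f)}+O(p^{-1})\ll p^{-\kappa}.
\end{equation}

On the other hand, the Hecke relations and Lemma \ref{first} give
\[
\mathcal Q=\sum_d|b_d|^2+O(D_2^2p^{-1+\eps}),\qquad\text{where}\quad b_d=\sum_m\frac{a_{dm}}{\sqrt m}.
\]
The error term is $O(p^{-3/50+\eps})$. By M\"obius inversion $a_n=\sum_j\mu(j)b_{nj}/\sqrt j$, so \eqref{div} shows that $\|b\|\gg p^{-\eps}\|a\|$. Hence $\mathcal Q\gg p^{-\eps}$. This contradicts \eqref{upper} for large $p$, and the theorem follows.

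\section{Proof of Theorem \ref{thm2}}

Suppose that $\sum_{n\leq D}t_nT_n\mathbf e=0$. By \eqref{wind},
\[
L(f,\half)\sum_{n\leq D}t_n\sqrt n\,\lambda_f(n)=0
\]
for every $f\in S_2^*(p)$. Theorem \ref{thm1} then forces $t_1=\cdots=t_D=0$.

Theorem \ref{thm1} also says that no non-zero linear form on $\mathbb C^D$ vanishes at all the vectors $(\lambda_f(1),\ldots,\lambda_f(D))$ with $L(f,\half)\neq0$. These vectors therefore span $\mathbb C^D$, which is the second assertion.

\end{document}
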